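\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\B{\mathbb B}
\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cW{\mathcal W}\def\cF{\mathcal F}
\def\sS{\mathsf S}\def\sL{\mathsf L}
\def\q{{\bf q}}\def\ba{{\bf a}}\def\bb{{\bf b}}
\def\e{\varepsilon}\def\l{\lambda}\def\d{\partial}\def\z{\zeta}
\def\res{\mathop{\rm res}}\def\tr{\mathop{\rm tr}}
\def\Im{\mathop{\rm Im}}\def\Re{\mathop{\rm Re}}

\begin{document}
\title{Exact KP tau-functions and Frobenius structures\\ on Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} An entire tau-function of the KP hierarchy is attached to every spectral curve, of any genus and degree. Its complete asymptotic expansion is found for times of order $1/\e$, with exponentially small error. On this scale the curve moves according to the Whitham equations, and the expansion is the theta-functional series of Eynard--Mari\~no and Borot--Eynard. As a consequence, Krichever's averaging method is justified locally for all nondegenerate analytic solutions of the Whitham equations on any Hurwitz space. Three averages of the same tau-function over its theta characteristics give the potentials of Dubrovin's Hurwitz Frobenius manifolds, of Shramchenko's deformations and of the real doubles.

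\tableofcontents

\section{Introduction}

Frobenius structures on Hurwitz spaces have their origin in the theory of modulated waves \cite{D}. A finite-gap solution of an integrable equation is written in terms of the theta function of a Riemann surface. Suppose that the surface changes slowly, over distances of order $1/\e$. Whitham's averaging method was developed for several phases in \cite{FFM}, and for the Kadomtsev--Petviashvili (KP) equation
\begin{equation}\label{KP}
(4u_{t_3}-6uu_{t_1}-u_{t_1t_1t_1})_{t_1}=3u_{t_2t_2}
\end{equation}
in \cite{Kr88}. It predicts that the moduli of the surface obey a system of hydrodynamic type in the slow variables $T_n=\e t_n$. On a Hurwitz space of coverings $(\cL,\l)$ this system is
\begin{equation}\label{Wh}
dp_1(P_i)\,\frac{\d\l_i}{\d T_n}=dp_n(P_i)\,\frac{\d\l_i}{\d T_1}\;.
\end{equation}
Here $P_i$ are the ramification points, $\l_i$ are the branch points, and $dp_n$ are normalized differentials of the second kind. Vanishing $a$-periods of $dp_n$ lead to Dubrovin's Frobenius manifolds \cite{D}. A linear relation between the $a$- and $b$-periods leads to Shramchenko's deformations \cite{Sh}. Purely imaginary periods, which correspond to the normalization of \cite{Kr88}, lead to the real doubles of \cite{Sh2}. The meaning of real doubles in applications is one of the questions raised at the end of \cite{Sh}.

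These constructions do not show that a solution of (\ref{Wh}) describes actual solutions of (\ref{KP}). With several phases even the formal expansion meets small divisors, and general schemes such as \cite{Mal} assume that the equations for the corrections are solvable. Rigorous multiphase asymptotics are known for particular classes of curves, mostly hyperelliptic, which come with a scattering problem or a matrix integral; see \cite{DVZ,DKMVZ,KMM,BG}. For a general curve, Eynard and Mari\~no \cite{EM} and Borot and Eynard \cite{BE} combined the theta function with topological recursion into a series in $\e$. The conjecture of \cite{BE} that this series is KP integrable was proved by Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{ABDKS}; see also Guo, Ji and Zhang \cite{GJZ}. These are statements about formal series. To our knowledge, the existence of true solutions following a given solution of (\ref{Wh}) has been open for general coverings.

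Our main result, Theorem \ref{main}, provides such solutions on every Hurwitz space. We construct a KP tau-function $\tau(t;\chi)$, entire in the times and in the characteristics $\chi=(\alpha,\beta)\in\C^{2g}$, such that
\begin{equation}\label{intro}
\tau\Big(\frac T\e;\,\alpha+\frac\ba\e,\,\beta-\frac\bb\e\Big)\sim
\exp\Big(\frac{F_0}{\e^2}+\frac{2\pi i\,\ba\cdot\beta}{\e}+F_1\Big)\big(\theta[\chi](0)+\e Z_1+\e^2Z_2+\dots\big)
\end{equation}
for $T$ in a domain independent of $\e$. The right-hand side is evaluated on the moving curve. The vectors $\ba(T),\bb(T)$ are the Whitham phases, $F_1$ is expressed through the Bergman tau-function, and the $Z_k$ are explicit. Truncation at an order proportional to $1/\e$ leaves an error $O(e^{-\delta/\e})$ in the last factor. The validity of the averaging method follows (Theorem \ref{whitham}); for real M-curves the solutions are real and smooth in the whole domain.

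The construction rests on one observation. When the branch points move, the covering changes only inside small discs around the $P_i$. We remove these discs and impose on the Baker--Akhiezer function a boundary condition made of Airy functions. This defines a tau-function as a Fredholm determinant. A translation of the times by $T/\e$ turns the boundary problem {\it exactly} into the same problem on the moved curve, where the determinant is again close to one. Airy functions at branch points are the standard local model of the steepest descent method \cite{DKMVZ}; here they define the solution. We also borrow the use of the Szeg\H o kernel from \cite{Kor}, the gluing determinants from \cite{SW,GL}, and the operators of Kac and Schwarz \cite{KS}. At the formal level, placing a Kontsevich--Witten tau-function at each branch point is the decomposition of \cite{Giv,KO,DOSS}.

Our second result, Theorem \ref{frob}, derives the Frobenius structures from this one function. The mean of $\tau$ over $\beta$ gives the potential of Dubrovin's manifold. A Gaussian average with matrix $\q$ gives the deformation of \cite{Sh}. The mean of $|\tau|^2$ over all real characteristics gives the real double: the Schiffer and Bergman kernels appear upon averaging. For related formal transformations see \cite{BS,ABK}.

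The results are local in the slow variables and require analytic data. We make no claim about the stability of the solutions, and they may have poles outside the domain considered.

Section \ref{sW} introduces spectral curves and their Whitham deformations. The tau-function is built in Section \ref{sT} and its asymptotics is proved in Section \ref{sA}. Sections \ref{sM} and \ref{sF} contain the two applications. Section \ref{sE} compares the formulas with the $G$-functions of \cite{Sh} in genus one.

\section{Whitham equations on Hurwitz spaces}\label{sW}

\subsection{Hurwitz spaces and bidifferentials}

We follow the notation of \cite{Sh}. A point of $\widehat M_{g;n_0,\dots,n_m}$ is a Riemann surface $\cL$ of genus $g$ with a canonical basis of cycles $\{a_k;b_k\}$ and a meromorphic function $\l$. The poles $\infty^j$ of $\l$ have orders $n_j+1$, and its other critical points $P_1,\dots,P_L$ are simple. We use the local parameters $x_i=\sqrt{\l-\l_i}$ at $P_i$ and $z=\l^{-1/(n_0+1)}$ at $\infty^0$. Values of differentials at $P_i$ are taken with respect to $x_i$. Derivatives with respect to parameters are taken at fixed $\l$ unless we say otherwise.

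Let $\omega$ be the vector of normalized holomorphic differentials, $\B$ the matrix of $b$-periods, $E$ the prime form and $W=d_Pd_{P'}\log E(P,P')$. The deformed bidifferential and the Schiffer and Bergman kernels are
$$
W_\q=W-2\pi i\,\omega(P)\cdot(\B+\q)^{-1}\omega(P'),
$$
$$
\Omega=W-\pi\,\omega(P)\cdot(\Im\B)^{-1}\omega(P'),\qquad B=\pi\,\omega(P)\cdot(\Im\B)^{-1}\overline{\omega(P')}.
$$
We assume that $\q$ is symmetric and $\Im\q\ge0$, so that $\B+\q$ is invertible. Let $S_i^W$ be the value at $(P_i,P_i)$ of $W-dx_idx_i'/(x_i-x_i')^2$. The Rauch formula and the definition of the Bergman tau-function $\tau_W$ read (see \cite{KK,Sh})
\begin{equation}\label{rauch}
\d_{\l_i}\B_{kl}=\pi i\,\omega_k(P_i)\omega_l(P_i),\qquad \d_{\l_i}\log\tau_W=-\tfrac12S_i^W .
\end{equation}
The differential $dp_n^0=-\res_{\infty^0}z^{-n}W$ has zero $a$-periods and principal part $d(z^{-n})$. Its vector of $b$-periods is $2\pi iU_n$, where $U_n=-\res_{\infty^0}z^{-n}\omega$.

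\subsection{Spectral curves and Whitham families}

A {\it spectral curve} is a covering together with local parameters at the $P_i$ which are odd in $x_i$:
\begin{equation}\label{zeta}
\z_i=\kappa_ix_i(1+\kappa_i'x_i^2+\dots),\qquad\kappa_i\ne0 .
\end{equation}
In the language of topological recursion, $\z_i^2d\z_i$ is the odd part of the differential $y\,d\l$ at $P_i$.

Fix $\rho>0$ such that the sets $|\z_i|\le4\rho$ are disjoint coordinate discs which avoid $\infty^0$ and the basis cycles. Let $\gamma_i$ be the circle $|\z_i|=\rho$, and let $\cL^\circ$ be the part of $\cL$ outside these circles. All nearby coverings contain the same surface $\cL^\circ$ with the same function $\l$. They differ only inside the $\gamma_i$.

\begin{definition}
A {\bf Whitham family} through a spectral curve consists of coverings $\cL_T$, with $\cL_0=\cL$, and additively multivalued holomorphic functions $\sigma(P,T)$ on $\cL^\circ\setminus\infty^0$, with $\sigma(P,0)=0$. Both depend holomorphically on $T$ near $0\in\C^N$, and
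\begin{enumerate}
\item near $\infty^0$ we have $\sigma=\sum_{n\le N}T_nz^{-n}-\sum_{n\ge1}c_n(T)z^n/n$;
\item the function $\sigma+\z_i^3/3$ continues holomorphically into the disc of $\cL_T$ bounded by $\gamma_i$, and has a critical point at $P_i$.
\end{enumerate}
\end{definition}

Separating the odd and even parts in the second condition, we get
\begin{equation}\label{local}
\sigma+\tfrac13\z_i^3=\tfrac13\z_i(T)^3+(\mbox{a holomorphic function of }\l)
\end{equation}
with an odd local parameter $\z_i(T)$ on $\cL_T$ such that $\z_i(0)=\z_i$. Thus each $\cL_T$ is a spectral curve, and $\kappa_i,\kappa_i'$ become functions of $T$. We take $T$ so small that $|\z_i(T)|\le3\rho$ is a coordinate disc and $\rho/2<|\z_i(T)|<2\rho$ on $\gamma_i$.

Write $\d_n=\d/\d T_n$, $p_n=\d_n\sigma$ and
$$
\oint_ad\sigma=2\pi i\,\ba,\qquad\oint_bd\sigma=2\pi i\,\bb,\qquad\ba_n=\d_n\ba,\qquad\bb_n=\d_n\bb .
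$$
Fix $i$ and put $\z=\z_i(T)$. Since $\d_nx_i=-\d_n\l_i/(2x_i)$, formula (\ref{zeta}) gives
\begin{equation}\label{w}
w:=\d_n\z=\sum_{m\ge0}e_m\z^{2m-1},\qquad e_0=-\tfrac12\kappa_i^2\,\d_n\l_i,\qquad e_1=\d_n\log\kappa_i-2\kappa_i'\,\d_n\l_i .
\end{equation}
By (\ref{local}) the odd part of $p_n$ is $\z^2w$. Hence $dp_n$ is holomorphic on $\cL_T\setminus\infty^0$, and
\begin{equation}\label{pn}
dp_n=dp_n^0+2\pi i\,\ba_n\cdot\omega,\qquad\bb_n=U_n+\B\ba_n,\qquad dp_n(P_i)=-\tfrac12\kappa_i^3\,\d_n\l_i .
\end{equation}
We define two functions of $T$ by
\begin{equation}\label{F}
\d_nF_0=c_n-2\pi i\,\ba\cdot\bb_n,\quad F_0(0)=0;\qquad F_1=-\frac12\log\tau_W-\frac18\sum_i\log\kappa_i .
\end{equation}
The equations for $F_0$ are compatible. Indeed, by (\ref{pn}) the expression $\d_mc_n-2\pi i\,\ba_m\cdot\bb_n$ equals $-\res z^{-n}dp_m^0-2\pi i\,\ba_m\cdot\B\ba_n$, which is symmetric in $m$ and $n$.

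\subsection{Systems of hydrodynamic type}

We consider three normalizations of differentials:
$$
(\infty)\quad\oint_a=0;\qquad\quad(\q)\quad\oint_b+\,\q\oint_a=0;\qquad\quad(\R)\quad\mbox{all periods are purely imaginary.}
$$
Each can be achieved in a unique way by adding a holomorphic differential. In case $(\R)$ the condition is imposed for real $T$, and ``analytic'' means real-analytic. In this case $dp_n+\overline{dp_n}$ has no periods, so it equals $-2\Re\res_{P'=\infty^0}z(P')^{-n}(\Omega(P,P')+B(\bar P,P'))$. Therefore (\ref{Wh}) and its complex conjugate form a diagonal system in $\l_i,\bar\l_i$ associated with the Darboux--Egoroff metrics of the real double \cite{Sh2,Sh}.

The next proposition is a form of the hodograph method of \cite{Ts,Kr88}.

\begin{proposition}\label{hod}
Fix one of the three normalizations.

{\rm(a)} Through every spectral curve there passes a Whitham family with normalized $d\sigma$. Its branch points solve (\ref{Wh}).

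{\rm(b)} Every analytic solution of (\ref{Wh}) near $T=0$ such that $dp_1(P_i)\,\d_1\l_i\ne0$ for all $i$ comes from a Whitham family with normalized $d\sigma$.
\end{proposition}

{\it Proof.} (a) On a nearby covering let $\Psi$ be the normalized differential which is holomorphic off $\infty^0$ and the $\gamma_i$, has principal part $d\sum T_nz^{-n}$, and increases by $\z_i^2d\z_i$ when we cross $\gamma_i$ inwards. Write $\Psi=(\psi_{i0}+\psi_{i1}x_i+\psi_{i2}x_i^2+\dots)dx_i$. For $T=0$ on the initial covering, $\Psi$ is zero outside the circles and equals $\z_i^2d\z_i$ inside. So $\psi_{i0}=0$ and $\psi_{i2}=\kappa_i^3$ there.

Differentiate $\Psi$ at this point along any real direction $\dot\l$ in the Hurwitz space. The derivative is normalized and has no jumps. It has no poles because $\psi_{i0}=0$. Hence it vanishes, and its value at $P_i$ gives $\dot\psi_{i0}=\kappa_i^3\dot\l_i/2$. By the implicit function theorem the equations $\psi_{i0}=0$ determine analytic functions $\l_i(T)$. Put $\sigma=\int\Psi$ on $\cL^\circ$, with no constant term at $\infty^0$. In case $(\R)$ we continue $\l_i(T)$ and $\ba(T)$ to complex $T$ and fix $\Psi$ there by its $a$-periods. Equations (\ref{Wh}) follow from (\ref{pn}).

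(b) Choose the primitives $p_n=z^{-n}+O(z)$. By (\ref{Wh}) the normalized differential $\d_ndp_m-\d_mdp_n$ has no poles, so $\d_np_m=\d_mp_n$. Continue all data to complex $T$ and put $\sigma=\int_0^T\sum p_ndT_n$ on $\cL^\circ$.

Near $P_i$ consider the space with coordinates $(x_i,T)$. Since $\d_1\l_i\ne0$, the functions $\l,x_i,T_2,\dots,T_N$ are also coordinates. On each level set of $\l$ the form $\sum p_n^{\rm odd}dT_n$ is closed, odd in $x_i$, and vanishes at $x_i=0$. Its primitive $h_i$ vanishing at $x_i=0$ is odd, and
$$
h_i=-\frac{2\,dp_1(P_i)}{3\,\d_1\l_i}\,x_i^3+O(x_i^5).
$$
Define $\z_i$ by $\z_i^3/3=h_i|_{T=0}$, choose $\rho$, and then take $T$ small. On $\gamma_i$ the odd part of $\sigma$ is $h_i-\z_i^3/3$. The even part is an integral of functions of $\l$ holomorphic in the disc. This is the second condition of the definition. $\Box$

\section{Construction of the tau-function}\label{sT}

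In this section the spectral curve is any member $\cL_T$ of a Whitham family. We write $\z_i$ for $\z_i(T)$; the contours $\gamma_i$ do not depend on $T$.

\subsection{Szeg\H o kernel}

For $\chi=(\alpha,\beta)\in\C^{2g}$ put $\theta[\chi](v)=\sum_{k\in\Z^g+\alpha}\exp(\pi i\,k\cdot\B k+2\pi i\,k\cdot(v+\beta))$. Then
\begin{equation}\label{dtheta}
\d_\beta\theta=\d_v\theta,\qquad\d_\alpha\theta=\B\,\d_v\theta+2\pi i(v+\beta)\theta .
\end{equation}
Let $f$ denote the collection of principal parts $\xi=\sum t_nz^{-n}$ at $\infty^0$ and $\sum_{m\ge1}y_{im}\z_i^{-m}$ at $P_i$. Any finite number of the variables $t_n,y_{im}$ may be nonzero. Let $W(f)$ be the sum of the double residues of $f(P)f(P')W(P,P')$ over all ordered pairs of these points. When the two points coincide, we first subtract from $W$ its polar part in the parameter $z$ or $\z_i$. Krichever's tau-function is
\begin{equation}\label{kr}
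\vartheta(t,y;\chi)=e^{W(f)/2}\,\theta[\chi]\Big(-\sum\res f\omega\Big).
\end{equation}

Cut $\cL$ along the basis cycles. By a {\it section} we mean a half-differential $F$ such that $e^{-\xi}F$ is holomorphic at $\infty^0$ and $F$ has multipliers $e^{2\pi i\alpha_k}$, $e^{-2\pi i\beta_k}$ along $a_k,b_k$. The multipliers are relative to the spin structure with zero characteristics. Put $Ut=\sum U_nt_n$. If $\theta[\chi](Ut)\ne0$, no nonzero section is holomorphic on $\cL\setminus\infty^0$, and the section with one simple pole, of residue $1$ at $P'$, is
$$
\cS(P,P')=\exp\Big(\sum t_n\int_{P'}^Pdp_n^0\Big)\,\frac{\theta[\chi](Ut+\int_{P'}^P\omega)}{\theta[\chi](Ut)\,E(P,P')}\;.
$$

We need Fay's determinant identity (\cite{Fay}, Corollary 2.19) in three forms. For a point $Q$ with local coordinate $z$ or $\z_i$ equal to $s$, let $[Q]$ be the shift of the corresponding times by $(s,s^2/2,s^3/3,\dots)$. Take $Q_1,\dots,Q_\ell,R_1,\dots,R_\ell$ near $\infty^0$, and put $t'=t-\sum[Q_j]+\sum[R_j]$ and $\Sigma_{jk}=\cS(Q_j,R_k)$. Then
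\begin{gather}
\det\Sigma=e^{\sum(\xi(Q_j)-\xi(R_j))}\det\Big(\frac1{z(Q_j)-z(R_k)}\Big)\frac{\vartheta(t',0)}{\vartheta(t,0)}\;,\label{F1}\\
\cS(P,P')|_{t'}=\cS(P,P')-\sum_{j,k}\cS(P,R_k)(\Sigma^{-1})_{kj}\cS(Q_j,P').\label{F2}
\end{gather}
Let $\cC(P,P')$ be $\sqrt{d\z_i\,d\z_i'}/(\z_i-\z_i')$ if both points lie in the $i$-th disc, and zero if they lie in different discs. If the points $Q_j,R_j$ lie in the discs, with equally many $Q$'s and $R$'s in each, then
\begin{equation}\label{F3}
\det\cS(Q_j,R_k)=\det\cC(Q_j,R_k)\;\frac{\vartheta(t,-\sum[Q_j]+\sum[R_j])}{\vartheta(t,0)}\;.
\end{equation}

\subsection{Boundary conditions at the ramification points}

Let $H$ be the space of square integrable half-differentials on $\bigcup\gamma_i$, with the pairing $\langle f,h\rangle=\frac1{2\pi i}\sum\oint_{\gamma_i}fh$. We identify them with functions by means of $\sqrt{d\z_i}$. The Cauchy projections $\Pi_\pm$ split $H$ into the closed spans $H_+$ and $H_-$ of the nonnegative and the negative powers of the $\z_i$. They depend holomorphically on $T$, since the kernels $\cC$ for two values of $T$ differ by a kernel holomorphic near the contours.

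Define $\sS:H_-\to H_+$ by $(\sS f)(P)=\langle(\cS-\cC)(P,\cdot),f\rangle$. The kernel is holomorphic for $|\z|,|\z'|\le3\rho$, so its Taylor series converges to $\sS$ in the trace norm. Let $V\subset H$ be the space of boundary values of holomorphic sections of Hardy class on $\cL^\circ\setminus\infty^0$. If $\theta[\chi](Ut)\ne0$, then
\begin{equation}\label{V}
V=\{f+\sS f:\;f\in H_-\}.
\end{equation}
Indeed, $f+\sS f$ is the boundary value of $\langle\cS(P,\cdot),f\rangle$. An element of $V\cap H_+$ extends into the discs and therefore vanishes.

Let $K=\bigoplus K_i:H_+\to H_-$ be a bounded operator acting on each contour separately. Put
\begin{equation}\label{tauK}
\cW=\{h+Kh:\;h\in H_+\},\qquad\tau_K(t;\chi)=\vartheta(t,0;\chi)\,\det(1-K\sS).
\end{equation}
For $r(\z)=\sum_{m\ge1}r_m\z^m$ let $\sS_r$ be the operator on one contour with the kernel $(e^{r(\z')-r(\z)}-1)/(\z-\z')$. Put $\Delta_i(r)=\det(1-K_i\sS_r)$.

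\begin{lemma}\label{bos}
If $K$ has finitely many nonzero matrix entries in the monomial bases, then
$$
\tau_K=\prod_i\Delta_i\big(\d_{y_{i1}},\tfrac12\d_{y_{i2}},\tfrac13\d_{y_{i3}},\dots\big)\,\vartheta(t,y;\chi)\Big|_{y=0}.
$$
\end{lemma}

{\it Proof.} The determinant is a finite linear combination of minors of $\sS$ with equally many rows and columns in each disc. These minors are Taylor coefficients of $\det(\cS-\cC)(Q_j,R_k)$. Expand this determinant in products of minors of $\cC$ and $\cS$ and apply (\ref{F3}). After multiplication by $\vartheta(t,0)$ we get a linear combination of $y$-shifts of $\vartheta$ whose coefficients depend only on the coordinates of the points. To identify this operator, apply it to $\exp\sum m\,r_{im}y_{im}$. The result is the same determinant with $\cS$ replaced by the block diagonal kernel $e^{r_i(\z')-r_i(\z)}\cC$. Its Taylor coefficients are polynomials in $r$, and the original combination of them is $\prod\Delta_i(r_i)$. $\Box$

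Suppose that $\theta[\chi](Ut)\ne0$. By (\ref{V}), the determinant in (\ref{tauK}) is nonzero exactly when $V\cap\cW=0$. In that case there is a unique section on $\cL^\circ$ with a simple pole of residue $1$ at $P'$ and with boundary values in $\cW$, namely
\begin{equation}\label{dressed}
\widetilde\cS(P,P')=\cS(P,P')+\big\langle\cS(P,\cdot),\,(1-K\sS)^{-1}K\,\cS(\cdot,P')\big\rangle .
\end{equation}
Let $J$ be the differential given by the constant term of $\widetilde\cS$ on the diagonal.

\begin{proposition}\label{tau}
The function $\tau_K$ is entire in $(t,\chi)$, holomorphic in $K$ and $T$, and bounded when $t,\chi,K$ are bounded. It satisfies the Hirota equations of the KP hierarchy. Moreover,
\begin{equation}\label{logder}
\d_{t_n}\log\tau_K=-\res_{\infty^0}z^{-n}J,\qquad\d_\beta\log\tau_K=\oint_aJ,\qquad\d_\alpha\log\tau_K=\oint_bJ+2\pi i\beta ,
\end{equation}
and for $k\in\Z^g$
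\begin{equation}\label{per}
\tau_K(t;\alpha+k,\beta)=\tau_K(t;\alpha,\beta),\qquad\tau_K(t;\alpha,\beta+k)=e^{2\pi i\,\alpha\cdot k}\tau_K(t;\alpha,\beta).
\end{equation}
\end{proposition}

{\it Proof.} Truncating the Taylor series of $\sS$ has the same effect on the determinant as truncating the matrix of $K$. By Lemma \ref{bos} the truncated functions are holomorphic everywhere. Off the divisor $\theta[\chi](Ut)=0$ they converge and are bounded, locally uniformly in $(t,\chi,T)$ and uniformly for bounded $K$. The maximum principle extends both properties across the divisor. Formulas (\ref{per}) hold because $\cS$ is periodic in $\chi$.

By (\ref{F2}), the shift $t\to t'$ changes $\sS$ by an operator of rank $\ell$. Using (\ref{dressed}), we see that it multiplies $\det(1-K\sS)$ by $\det\widetilde\cS(Q_j,R_k)/\det\Sigma$. So (\ref{F1}) remains true with $\cS,\vartheta$ replaced by $\widetilde\cS,\tau_K$. The cases $\ell=1,2$ give Fay's trisecant identity for $\tau_K$, which is equivalent to the KP hierarchy \cite{TT}. The case $\ell=1$ with $Q_1\to R_1$ gives the first formula in (\ref{logder}).

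For $K=0$ we have $J=\sum t_ndp_n^0+\omega\cdot\d_v\log\theta[\chi](Ut)$, and the other two formulas follow from (\ref{dtheta}). Differentiating the multipliers of $\cS$ and applying Cauchy's formula on the cut surface, we get
$$
\d_{\beta_k}\cS(P,P')=-\oint_{a_k}\cS(P,R)\cS(R,P'),\qquad\d_{\alpha_k}\cS(P,P')=-\oint_{b_k}\cS(P,R)\cS(R,P').
$$
Hence the $\beta$- and $\alpha$-derivatives of $\log\det(1-K\sS)$ are the $a$- and $b$-periods of the last term of (\ref{dressed}) restricted to the diagonal. $\Box$

\subsection{Airy boundary conditions}

We write $f\sim\sum f_n\e^n$ if there is a constant $C$ such that
$$
\Big\|f-\sum_{n<k}f_n\e^n\Big\|\le(Ck\e)^k\qquad\mbox{for all }k\ge1\mbox{ and all small }\e>0 .
$$
A suitable $k$ proportional to $1/\e$ makes the remainder $O(e^{-\delta/\e})$. Such Gevrey expansions can be differentiated with respect to holomorphic parameters. They are also preserved by bounded holomorphic maps of Banach spaces: the truncated sum stays near $f_0$ for complex $|\e|\le{\rm const}/k$, and Cauchy's estimate applies.

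For $j=0,1,2$ the Airy equation $4\e^2\varphi''(s)=s\,\varphi(s)$ has a solution $\varphi_j$ such that
\begin{equation}\label{airy}
\varphi_j(\z^2)=\z^{-1/2}e^{\z^3/3\e}A_0(\z),\qquad2\e\varphi_j'(\z^2)=\z^{-1/2}e^{\z^3/3\e}A_1(\z),
\end{equation}
$$
A_0\sim1+\frac5{24}\,\frac\e{\z^3}+\dots,\qquad A_1\sim\z\Big(1-\frac7{24}\,\frac\e{\z^3}+\dots\Big)
$$
uniformly for $|\z|\ge\rho/2$ in the sector $|\arg\z-(2j+1)\pi/3|\le5\pi/12$. The two series in $\e/\z^3$ do not depend on $j$ (see \cite{Ol}).

Divide $\gamma_i$ into the three arcs $|\arg\z_i(0)-(2j+1)\pi/3|\le\pi/3$. The arcs are fixed, and for small $T$ the function $\z_i=\z_i(T)$ maps the $j$-th arc into the $j$-th sector. Using $\varphi_j$ on the $j$-th arc, we obtain bounded functions $A_0,A_1$ on $\gamma_i$. Define an operator $M$ on $H$ by
$$
M(h_0+\z_ih_1)=h_0A_0+h_1A_1\qquad\mbox{for even functions }h_0,h_1\mbox{ on }\gamma_i .
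$$
It has an expansion $M\sim1+\e M_1+\dots$ in the operator norm, uniformly in $T$. Therefore
$$
\cW^T:=MH_+
$$
is the graph of $K=\Pi_-M(\Pi_+M|_{H_+})^{-1}$. We denote the corresponding function (\ref{tauK}) by $\tau^T(t;\chi)$.

We have $K\sim\widehat K=\sum_{n\ge1}\e^n\widehat K_n$. The operator $\widehat K_n$ lowers the degree of monomials by $3n$, so it has a finite matrix, which does not depend on $T$. For example,
\begin{equation}\label{K1}
\widehat K_1:\qquad1\mapsto\tfrac5{24}\z^{-3},\qquad\z\mapsto-\tfrac7{24}\z^{-2},\qquad\z^2\mapsto\tfrac5{24}\z^{-1}.
\end{equation}
By \cite{KS,Kon}, the tau-function $\det(1-\widehat K\sS_r)$ of the span of the formal series $\z^{2m}A_0,\z^{2m}A_1$ is the Kontsevich--Witten series
$$
\tau_{KW}(r)=\exp\sum_{h,n}\frac{\e^{2h-2+n}}{n!}\sum_{d_1,\dots,d_n}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_h\prod_j(2d_j+1)!!\,r_{2d_j+1}=1+\e\Big(\frac{r_1^3}6+\frac{r_3}8\Big)+\dots
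$$
(the normalization can be checked with (\ref{K1})). For a function $\Phi$ of the variables $y$ put
$$
\cG[\Phi]=\prod_{i=1}^L\tau_{KW}\big(\d_{y_{i1}},\tfrac12\d_{y_{i2}},\dots\big)\,\Phi\,\Big|_{y=0}.
$$
Let $\vartheta^T$ be the function (\ref{kr}) of $\cL_T$. Proposition \ref{tau} and Lemma \ref{bos} give
\begin{equation}\label{exp}
\tau^T(t;\chi)\;\sim\;\vartheta^T(t,0;\chi)\det(1-\widehat K\sS)\;=\;\cG[\vartheta^T],
\end{equation}
uniformly for small $T$ and bounded $(t,\chi)$. Each coefficient of $\cG[\vartheta^T]$ is a finite linear combination of derivatives of the theta function. By the graph expansion of topological recursion \cite{KO,DOSS}, this is the series of \cite{EM,BE} without its exponential prefactor. We shall not use this identification.

\section{Asymptotics of the tau-function}\label{sA}

We define the {\it tau-function of a spectral curve} by $\tau=e^{F_1(0)}\tau^0$. It depends on the curve, on $\rho$ and on $\e$, but not on a Whitham family.

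\begin{theorem}\label{main}
For small $\e>0$ the function $\tau(t;\chi)$ is entire and satisfies the Hirota equations of the KP hierarchy. For every Whitham family through the spectral curve,
$$
\tau\Big(\frac T\e+t;\,\alpha+\frac\ba\e,\,\beta-\frac\bb\e\Big)\,\exp\Big(-\frac{F_0}{\e^2}-\frac{\sum c_nt_n+2\pi i\,\ba\cdot\beta}\e-F_1\Big)\;\sim\;\cG[\vartheta^T](t;\chi).
$$
The expansion is uniform for $T$ in a neighbourhood of $0\in\C^N$ independent of $\e$, for bounded $\chi$, and for any fixed finite set of bounded times $t_n$.
\end{theorem}

The proof consists of an exact identity and the computation of a scalar factor.

\subsection{Change of the spectral curve}

\begin{lemma}\label{exact}
There is a nonvanishing holomorphic function $C(T)$, depending on $\e$, such that $C(0)=1$ and
\begin{equation}\label{id}
\tau^0\Big(\frac T\e+t;\,\alpha+\frac\ba\e,\,\beta-\frac\bb\e\Big)=C(T)\,e^{(\sum c_nt_n+2\pi i\,\ba\cdot\beta)/\e}\;\tau^T(t;\alpha,\beta)
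\end{equation}
for all $t$ and $\chi$.
\end{lemma}

{\it Proof.} Put $s_T=\z_i(T)^2$. This is a conformal function of $\l$ near the closed disc bounded by $\l(\gamma_i)$, and the disc does not depend on $T$. By (\ref{airy}), the $i$-th component of $\cW^T$, multiplied by $e^{\z_i(T)^3/3\e}$, consists of the half-differentials equal to
\begin{equation}\label{module}
\big(h_0(\l)\varphi_j(s_T)+h_1(\l)\varphi_j'(s_T)\big)\sqrt{ds_T}\qquad\mbox{on the $j$-th arc.}
\end{equation}
Here $h_0,h_1$ are arbitrary Hardy functions in that disc. The vectors $(\varphi_j,\varphi_j')(s_T)$ and $(\varphi_j,\varphi_j')(s_0)$ are related by the transfer matrix of the Airy equation from $s_0(\l)$ to $s_T(\l)$. This matrix is holomorphic in $\l$, invertible, and {\it the same for all $j$}. So is the scalar $\sqrt{ds_T/ds_0}$. Hence the space (\ref{module}) does not depend on $T$. It is also invariant under multiplication by nonvanishing holomorphic functions of $\l$. Now (\ref{local}) gives
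\begin{equation}\label{key}
e^{\sigma/\e}\,\cW^T=\cW^0 .
\end{equation}

Multiplication by $e^{\sigma/\e}$ also maps the sections on $\cL^\circ$ with parameters $(t;\alpha,\beta)$ bijectively onto those with the parameters on the left of (\ref{id}). Choose $\chi_*$ with $\theta[\chi_*](0)\ne0$ for all small $T$. By (\ref{exp}), $\tau^T\ne0$ near $(0;\chi_*)$. On the dense part of this neighbourhood where the theta function on the left of (\ref{id}) is nonzero too, both boundary problems are uniquely solvable. Their kernels (\ref{dressed}) are therefore related by
$$
\widetilde\cS^0(P,P')=e^{(\sigma(P)-\sigma(P'))/\e}\,\widetilde\cS^T(P,P'),\qquad\mbox{whence}\qquad J^0=J^T+d\sigma/\e .
$$
By (\ref{logder}), the two sides of (\ref{id}) have the same logarithmic derivatives in $t,\alpha,\beta$. So (\ref{id}) holds on an open set with a nonzero constant $C(T)$, and then everywhere, since both sides are entire. Evaluation at $(0;\chi_*)$ shows that $C$ is holomorphic. $\Box$

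\subsection{Variational formula}

The left-hand side of (\ref{id}) is annihilated by
$$
\nabla_n=\e^{-1}\delta_n-\d_n,\qquad\delta_n=\d_{t_n}+\ba_n\cdot\d_\alpha-\bb_n\cdot\d_\beta .
$$

\begin{lemma}\label{var}
If $t=0$ and $\theta[\chi](0)\ne0$, then $\nabla_n\log\cG[\vartheta^T]=2\pi i\,\ba_n\cdot\beta/\e+\d_nF_1$ as formal series in $\e$.
\end{lemma}

{\it Proof.} Write $\theta=\theta[\chi](0)$. By (\ref{dtheta}) and (\ref{pn}), $\delta_n\log\vartheta^T=2\pi i\,\ba_n\cdot\beta$ at $t=y=0$. So we have to prove that
\begin{equation}\label{goal}
\nabla_n\log\det(1-\widehat K\sS)=\d_n\log\theta+\d_nF_1 .
\end{equation}
We work with Laurent series in $\z=\z_i(T)$ and differentiate their coefficients. In each order of $\e$ the operator $\widehat K$ has a finite matrix, so all traces below are finite sums.

{\bf 1.} {\it Variation of $\sS$.} Let $\sL_w=w\,\d_\z+\frac12w'$ be the Lie derivative of half-differentials. With $w$ from (\ref{w}), put $Y=\e^{-1}p_n+\sL_w$ in each disc. Let $F=f+\sS f$, where $f$ is a fixed negative power of some $\z_i$. The additive monodromy and the singularity at $\infty^0$ of $\delta_nF$ are those of $p_nF$, so $\delta_nF-p_nF\in V$. The space of sections on $\cL^\circ$ does not depend on $T$, so the derivative of $F$ at fixed $\l$, which is $\d_nF+\sL_wF$, lies in $V$ as well. Thus $\nabla_nF-YF\in V$. Writing $Y_{+-}=\Pi_+Y\Pi_-$ and so on, we obtain from (\ref{V})
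\begin{equation}\label{ric}
\nabla_n\sS=Y_{+-}+Y_{++}\sS-\sS Y_{--}-\sS Y_{-+}\sS .
\end{equation}

{\bf 2.} {\it Invariance of the boundary condition.} Put
$$
D_m=e^{-\z^3/3\e}\,\sL_{\z^{2m-1}}\,e^{\z^3/3\e}=\e^{-1}\z^{2m+1}+\sL_{\z^{2m-1}}=\z^{2m}D_0+m\z^{2m-2}.
$$
Since $p_n^{\rm odd}=\z^2w$, we have $Y=\e^{-1}p_n^{\rm even}+\sum e_mD_m$. The Airy equation says that $\e D_0A_0=A_1$ and $\e D_0A_1=\z^2A_0$; also $[D_0,\z^2]=2$. Hence even functions, the $D_m$ and $Y$ all preserve the graph of $\widehat K$. This means that
\begin{equation}\label{inv}
Y_{-+}+Y_{--}\widehat K=\widehat KY_{++}+\widehat KY_{+-}\widehat K .
\end{equation}
Combining (\ref{ric}) and (\ref{inv}), we get
$$
\widehat K\,\nabla_n\sS=\widehat KY_{+-}(1-\widehat K\sS)+(1-\widehat K\sS)Y_{-+}\sS+[Y_{--},\widehat K\sS].
$$
Therefore
\begin{equation}\label{traces}
\nabla_n\log\det(1-\widehat K\sS)=-\tr\widehat KY_{+-}-\tr Y_{-+}\sS .
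\end{equation}

{\bf 3.} {\it The first trace.} Put $\nu(X)=\tr\widehat KX_{+-}$ in one disc. Suppose that $X$ and $X'$ preserve both $H_+$ and the graph of $\widehat K$. Then (\ref{inv}) for $X$ gives
$$
\tr\widehat K(X_{++}X'_{+-}-X'_{+-}X_{--})=-\tr\widehat KX_{+-}\widehat KX'_{+-}.
$$
The right-hand side is symmetric in $X$ and $X'$, so $\nu([X,X'])=0$. We have $[D_1,\z^{2m}]=2m\z^{2m}$ and $[D_1,D_m]=(2m-2)D_m$. Thus $\nu$ vanishes on $\z^{2m}$ for $m\ge1$ and on $D_m$ for $m\ge2$. It clearly vanishes on constants. It vanishes on $D_0$ because $\widehat K(1)$ has no term $\z^{-1}$. Finally, $\nu(D_1)=\frac5{24}-\frac7{24}+\frac5{24}=\frac18$ by (\ref{K1}). Using (\ref{w}), we find
\begin{equation}\label{tr1}
-\tr\widehat KY_{+-}=\sum_i\Big(-\frac18\,\d_n\log\kappa_i+\frac14\,\kappa_i'\,\d_n\l_i\Big).
\end{equation}

{\bf 4.} {\it The second trace.} In each disc $Y_{-+}$ maps $1\mapsto-\frac12e_0\z^{-2}$ and $\z\mapsto\frac12e_0\z^{-1}$, and kills the higher powers. If $\cS-\cC=\sum s_{kl}\z^k\z'^l$ in this disc, its contribution to $\tr Y_{-+}\sS$ is $\frac12e_0(s_{10}-s_{01})$.

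The regular part of $W$ at $P_i$ in the parameter $\z$ is $S_\z=\kappa_i^{-2}(S_i^W-\kappa_i')$, since the Schwarzian derivative of (\ref{zeta}) at $x_i=0$ is $6\kappa_i'$. Also $1/E=(\z-\z')^{-1}(1+\frac12S_\z(\z-\z')^2+\dots)$. Expanding the theta function in $\cS$, we get
$$
s_{10}-s_{01}=\kappa_i^{-2}\Big(\frac{(\omega(P_i)\cdot\d_v)^2\theta}\theta+S_i^W-\kappa_i'\Big).
$$
The heat equation and (\ref{rauch}) give $\d_{\l_i}\theta=\frac14(\omega(P_i)\cdot\d_v)^2\theta$. With the value of $e_0$ from (\ref{w}), we obtain
\begin{equation}\label{tr2}
-\tr Y_{-+}\sS=\d_n\log\theta-\frac12\,\d_n\log\tau_W-\frac14\sum_i\kappa_i'\,\d_n\l_i .
\end{equation}
The sum of (\ref{tr1}) and (\ref{tr2}) is the right-hand side of (\ref{goal}). $\Box$

\medskip
{\it Proof of Theorem \ref{main}.} The first assertion is contained in Proposition \ref{tau}. Apply $\nabla_n$ to the logarithm of (\ref{id}) at $(t;\chi)=(0;\chi_*)$:
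$$
\d_n\log C=\frac{c_n-2\pi i\,\ba\cdot\bb_n}{\e^2}-\frac{2\pi i\,\ba_n\cdot\beta}\e+\nabla_n\log\tau^T .
$$
The expansion (\ref{exp}) is uniform in the holomorphic parameters $T,t,\chi$, so it can be differentiated. By Lemma \ref{var},
$$
\d_n\log C=\e^{-2}\d_nF_0+\d_nF_1+O(e^{-\delta/\e}).
$$
Integration from $T=0$ gives $e^{F_1(0)}C=e^{F_0/\e^2+F_1}(1+O(e^{-\delta/\e}))$. It remains to substitute this and (\ref{exp}) into (\ref{id}). $\Box$

\begin{remark}{\rm
The proofs use the function $\l$ only in the discs. So Theorem \ref{main} holds for any compact Riemann surface with a marked point, a local parameter $z$ at this point, and functions $\l$ with simple critical points given near the $P_i$. This includes spectral curves on which $\l$ has logarithmic singularities.}
\end{remark}

\section{Modulated solutions of the KP equation}\label{sM}

\begin{theorem}\label{whitham}
Let $\l_i(T)$ be a real-analytic solution of the Whitham equations (\ref{Wh}) with normalization $(\R)$ on any Hurwitz space, defined near $0\in\R^N$, $N\ge3$. Assume that $dp_1(P_i)\,\d_1\l_i\ne0$ for all $i$. Fix real characteristics $\chi$ and put $\chi_T=(\alpha-\ba/\e,\,\beta+\bb/\e)$. For small $\e$ there is a solution $u^\e$ of the KP hierarchy, meromorphic in $\C^N$, such that
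$$
u^\e(T/\e)\sim\sum_{k\ge0}\e^ku_k(T,\chi_T),\qquad\sum_k\e^ku_k(T,\cdot)=2\,\d_{t_1}^2\log\cG[\vartheta^T]\Big|_{t=0}.
$$
The expansion holds in a neighbourhood of $0\in\R^N$ independent of $\e$, uniformly on the set where $|\theta[\chi_T](0)|$ exceeds any given positive number.

Suppose in addition that the coverings are M-curves, in the following sense. There is an antiholomorphic involution $\iota$ such that $\l\circ\iota=\bar\l$ and $z\circ\iota=\bar z$; it has $g+1$ ovals; the $a_k$ are the ovals not containing $\infty^0$; and $\iota b_k=-b_k$. If $\alpha=0$, then $u^\e$ can be chosen real and smooth in the whole neighbourhood, and the expansion is uniform there.
\end{theorem}

The term $u_0$ is Krichever's finite-gap solution for the surface $\cL_T$ with the Whitham phase $\chi_T$. The $u_k$ are periodic in the characteristics, and their only denominators are powers of $\theta[\chi_T](0)$. No Diophantine condition on the frequencies is needed.

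\medskip
{\it Proof.} Take the Whitham family given by Proposition \ref{hod}(b) and put $u^\e=2\d_{t_1}^2\log\tau(t;\chi)$. By (\ref{id}),
$$
u^\e(T/\e)=2\,\d_{t_1}^2\log\tau^T(t;\chi_T)\big|_{t=0}.
$$
For real $T$ the vectors $\ba,\bb$ are real. So (\ref{per}) allows us to move $\chi_T$ into the unit cube, and (\ref{exp}) gives the expansion.

On an M-curve the differentials $\omega$, $W$ and $dp_n^0$ are real with respect to $\iota$. Hence $\B$ and the $b$-periods of $dp^0_n$ are imaginary, so that $dp_n=dp_n^0$ and $\ba=0$. By Poisson's summation formula $\theta[0,\beta](0)>0$ for all real $\beta$. Therefore $\theta[\chi_T](0)$ is bounded away from zero, which gives smoothness and uniformity.

The involution permutes the functions $h_i$ from the proof of Proposition \ref{hod}(b) up to complex conjugation. Choose the cube roots $\z_i$ with the same property. For real $t,\beta$ and $\alpha=0$, conjugation of $\vartheta$ then amounts to conjugating the variables $y$ and permuting the discs. At $T=0$ all the $K_i$ have the same matrix, and it is real, because $A_0$ and $A_1$ commute with conjugation on the circle. By Lemma \ref{bos} the truncations of $\tau^0$ are real, and so is their limit. $\Box$

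\begin{remark}{\rm
Suppose that $\l=z^{-r}$ has no other poles. Multiplication by $e^{s\l^k}$ preserves $\cW^0$ and shifts $t_{kr}$ by $s$. By (\ref{logder}) the derivatives $\d_{t_n}\log\tau$ do not depend on $t_{kr}$. So the solutions attached to $\widehat M_{g;r-1}$ satisfy the $r$-th Gelfand--Dickey hierarchy.}
\end{remark}

\section{Frobenius manifolds, their deformations and real doubles}\label{sF}

Let $I=[0,1]^g$. Consider three averages of the tau-function of a spectral curve:
$$
Z_\infty=\int_I\tau(t;0,\beta)\,d\beta,\qquad Z_\R=\int_I\int_I|\tau(t;\alpha,\beta)|^2\,d\beta\,d\alpha,
$$
$$
Z_\q=\int_{\R^g}e^{\pi i\,\alpha\cdot\q\alpha}\Big(\int_Ie^{-2\pi i\,\alpha\cdot\beta}\tau(t;\alpha,\beta)\,d\beta\Big)d\alpha .
$$
Write $W(y)$ for the quadratic form $W(f)$ at $t=0$. Define $W_\q(y)$, $\Omega(y)$ and $B(y,\bar y)$ in the same way from the Taylor coefficients of the other kernels. Let $\bar\cG$ be the operation $\cG$ in independent variables $\bar y$.

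\begin{theorem}\label{frob}
Take the Whitham family of Proposition \ref{hod}(a) with normalization $(\infty)$, $(\q)$ or $(\R)$, respectively. Define $\cF$ by $\cF(0)=0$ and $\d_n\cF=c_n$ in the first two cases, and by $\cF(0)=0$ and $\d_n\cF=2\Re c_n$ in the third. Then
\begin{align*}
e^{-\cF/\e^2}Z_\infty(T/\e)&\sim e^{F_1}\;\cG\big[e^{W(y)/2}\big],\\
e^{-\cF/\e^2}Z_\q(T/\e)&\sim\frac{e^{F_1}}{\sqrt{\det(-i(\B+\q))}}\;\cG\big[e^{W_\q(y)/2}\big],\\
e^{-\cF/\e^2}Z_\R(T/\e)&\sim\frac{|e^{F_1}|^2}{\sqrt{\det(2\Im\B)}}\;\cG\bar\cG\big[e^{\Omega(y)/2+B(y,\bar y)+\bar\Omega(\bar y)/2}\big],
\end{align*}
uniformly for small complex $T$ in the first two cases and small real $T$ in the third.
\end{theorem}

{\it Proof.} By (\ref{per}), the function $e^{-2\pi i\,\alpha\cdot\beta}\tau$ is entire and periodic in $\beta$. So the $\beta$-contour in $Z_\infty$ and $Z_\q$ can be translated by any complex vector. The inner integral in $Z_\q$ at the point $\alpha+k$ is the $k$-th Fourier coefficient of this function. It decays faster than any exponential in $k$, uniformly for bounded complex $\alpha$. Since $\Im\q\ge0$, the outer integral converges and its contour can be translated as well. In $Z_\R$ the integrand is periodic in real $\chi$.

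In all three cases we may therefore substitute $(\alpha+\ba/\e,\,\beta-\bb/\e)$ for $(\alpha,\beta)$ and apply Theorem \ref{main}. In the first case $\ba=0$ and $\cF=F_0$. In the second case $\bb=-\q\ba$. The terms of order $1/\e$ in the exponent cancel, and the term of order $1/\e^2$ is $F_0+\pi i\,\ba\cdot\bb=\cF$. In the third case $\ba,\bb$ are real and $2\Re F_0=\cF$.

The expansion can be integrated term by term. This is clear for $Z_\infty$ and $Z_\R$. For $Z_\q$, the remainder satisfies (\ref{per}) and its bound holds for $|\Im\beta|\le1$; so its Fourier coefficients satisfy the same bound with an exponentially decaying factor.

It remains to integrate the theta function. We have
$$
\int_Ie^{-2\pi i\,\alpha\cdot\beta}\theta[\alpha,\beta](v)\,d\beta=e^{\pi i\,\alpha\cdot\B\alpha+2\pi i\,\alpha\cdot v}.
$$
For $\alpha=0$ this equals $1$. Its integral against $e^{\pi i\,\alpha\cdot\q\alpha}$ is
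$$
\det(-i(\B+\q))^{-1/2}\exp\big(-\pi i\,v\cdot(\B+\q)^{-1}v\big).
$$
Finally, Parseval's identity gives
\begin{align*}
\int_I\int_I\theta[\chi](v)\,\overline{\theta[\chi](v')}\,d\beta\,d\alpha
&=\int_{\R^g}e^{-2\pi\alpha\cdot\Im\B\,\alpha+2\pi i\,\alpha\cdot(v-\bar v')}d\alpha\\
&=\det(2\Im\B)^{-1/2}\exp\Big(-\frac\pi2(v-\bar v')\cdot(\Im\B)^{-1}(v-\bar v')\Big).
\end{align*}
Substitute $v=-\sum\res f\omega$ as in (\ref{kr}). The first Gaussian turns $W$ into $W_\q$. The second turns $W$ and $\bar W$ into $\Omega$ and $\bar\Omega$, and its mixed term is $B$. $\Box$

\medskip
Let us identify the terms of these expansions. Assume that $n_0\ge1$ and $dp_1(P_i)\ne0$. Then $-dp_1$ is the primary differential $\phi_{t^{0;1}}$ of \cite{Sh}. In case $(\R)$ it is the holomorphic part of $\Phi_{t^{0;1}}+\Phi_{t^{\overline{0;1}}}$.

{\it Order $\e^{-2}$.} The variational formulas for the kernels (\cite{Sh}, Section 2.2) give, in all three cases,
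$$
\d_{\l_i}(\d_n\d_m\cF)=\tfrac12\,dp_n(P_i)\,dp_m(P_i).
$$
Thus $\d_1^2\cF$ is the potential of the Darboux--Egoroff metric of the Frobenius structure, and $\cF$ is the logarithm of the tau-function of its hydrodynamic hierarchy.

{\it Order $\e^0$.} By (\ref{pn}) and (\ref{F}),
$$
F_1=-\frac12\log\tau_W-\frac1{24}\log\prod_idp_1(P_i)+\frac1{24}\sum_i\log\d_1\l_i+{\rm const}.
$$
The determinants in Theorem \ref{frob} replace $\tau_W$ by $\tau_W\det(\B+\q)$ and by $|\tau_W|^2\det\Im\B$. So the logarithm of each leading coefficient is $G+\frac1{24}\sum\log\d_1\l_i$ up to a constant. Here $G$ is the $G$-function of the corresponding structure (\cite{KK}; \cite{Sh}, Section 5), and for the real double the sum includes the $\bar\l_i$. This is the genus one free energy of \cite{DZ}.

{\it Higher orders.} The factor $\cG[e^{W(y)/2}]$ is Givental's sum over graphs \cite{Giv}. It gives the terms of genus at least two for Dubrovin's manifold \cite{DOSS,DNOPS}. The other two factors are the same sum over graphs, with $W$ replaced by the kernels which define the deformation and the real double.

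\section{Example in genus one}\label{sE}

Take $\l=\wp(\varsigma)+{\rm const}$ on the torus with periods $2w$ and $2w\mu$. Define the $\z_i$ by the differential $c\,\varsigma\,d\l$, so that $\kappa_i^3=2c\,d\varsigma(P_i)$. Let $\eta=\eta(\mu)$ be the Dedekind function. Up to numerical factors, $\tau_W=\eta^3w^{-1/2}$ and $\prod_id\varsigma(P_i)=w^6\eta^{-12}$, whence $e^{F_1}=\eta^{-1}c^{-1/8}$. At $t=0$ the leading terms of $\tau$, $Z_\infty$, $Z_\q$ and $Z_\R$ are therefore proportional to
$$
\frac{\theta[\chi](0)}{\eta\,c^{1/8}},\qquad\frac1{\eta\,c^{1/8}},\qquad\frac1{\eta\,c^{1/8}\sqrt{\mu+\q}},\qquad\frac1{|\eta|^2|c|^{1/4}\sqrt{\Im\mu}}\;.
$$
Let $c\,d\varsigma$ be the holomorphic part of the primary differential used in \cite{Sh}, Section 6; then $2c$ is the flat coordinate denoted there by $t_2$. The last three expressions are the exponentials of the $G$-functions of the Chazy Frobenius manifold, of its deformation and of its real double.

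\section*{Open problems}

Solutions of (\ref{Wh}) are hydrodynamic reductions of Krichever's averaged equations. It would be interesting to realize the general analytic solution of those equations by exact tau-functions. One would also like to follow our solutions up to a gradient catastrophe, where some $\kappa_i$ vanishes and the Airy equation should be replaced by the linear problem of a Painlev\'e equation.

The function $\tau$ depends on the auxiliary radius $\rho$, although its expansion does not. We do not know whether the boundary conditions can be chosen so that $\tau$ becomes a Borel sum of that expansion. We have also not treated the deformations of the real doubles from \cite{Sh}, nor the matrices $\q$ which violate the condition $\Im\q\ge0$.

\end{document}
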